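# Monge–Ampère equations with homogeneous densities: degenerations, medians and translators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $-n<\alpha<0$, we prove that every strictly convex solution of $\det D^2u=|x|^\alpha$ is asymptotically radial at the origin. This extends a theorem of Daskalopoulos–Savin from the plane to all dimensions. For densities that are only comparable to $|x|^\alpha$ we prove differentiability at the origin, and deduce that the center-outward median of multivariate statistics is a single point in every dimension. The same method, run at infinity, shows that each complete translator of the Gauss curvature flow with a sub-affine-critical power is an entire graph whose rescaled level sets converge to a unique shrinker.

## 1. Introduction

We study convex solutions of Monge–Ampère equations whose density behaves like a power of $|x|$, either at the origin or at infinity. The guiding observation is that an $\mathrm{SL}(n)$-degeneration of the sections forces a Mahler type volume to move in one direction, while a monotonicity formula forces it to move in the other.

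The model equation is
$$\det D^2u=|x|^\alpha\quad\text{in }\mathbb R^n,\qquad n\ge2,\quad \alpha>-n. \tag{MA}$$
It has the radial solution $c|x|^{2+\alpha/n}$. The equation is not affine invariant when $\alpha\neq0$, and the basic difficulty is that the sections of a general solution might become more and more eccentric as the scale changes. The following is known.

- For $\alpha>-1$ the measure $|x|^\alpha dx$ is doubling, so Caffarelli's theory gives $C^{1,\delta}$ regularity of strictly convex solutions (see [F1]). It does not determine the shape of the sections. For $\alpha\le-1$ the doubling property fails.
- For $n=2$, Daskalopoulos–Savin [DS] proved that solutions are asymptotically radial at the origin when $-2<\alpha<0$, and that this can fail when $\alpha>0$. Their arguments are two-dimensional.
- In all dimensions, Collins–Tong [CT] found a monotonicity formula for optimal transport between homogeneous doubling densities, and used it to study the shape of sections at the vertex of a cone.

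This leaves the following question.

**Question 1.1.** Let $n\ge3$ and $-n<\alpha<0$. Is a strictly convex solution of (MA) differentiable at the origin? Is it asymptotically radial there?

We answer both parts affirmatively. We call $u$ **strictly convex at the origin** if each supporting hyperplane at $0$ touches the graph at no other point. This is automatic for the equations below when $n=2$.

**Theorem 1.2.** *Let $n\ge2$ and $-n<\alpha<0$. Let $u$ be a convex Alexandrov solution of*
$$\det D^2u=f(x)|x|^\alpha,\qquad 0<\lambda\le f\le\Lambda,$$
*near the origin, and suppose that $u$ is strictly convex at the origin.*

*(i) The function $u$ is differentiable at $0$.*

*(ii) Suppose also that $|f(x)-f_0|\le C(|x|+|\nabla u(x)-\nabla u(0)|)^\delta$ a.e. near $0$, for constants $f_0>0$ and $\delta\in(0,1]$. Then, as $x\to0$,*
$$\partial u(x)=\nabla u(0)+\Big(\frac{nf_0}{n+\alpha}\Big)^{1/n}|x|^{\alpha/n}x+o\big(|x|^{1+\alpha/n}\big).$$
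*In particular, $u(x)-u(0)-\nabla u(0)\cdot x=(c+o(1))|x|^{2+\alpha/n}$ with $c>0$.*

The exponent $\alpha=1-n$ is of special interest in statistics. Let $\omega_n=|B_1|$. The **center-outward quantile map** $Q$ of a probability density $\rho$ on $\mathbb R^n$ is the optimal transport map from $(n\omega_n)^{-1}|x|^{1-n}\chi_{B_1}dx$ to $\rho\,dy$; see [CGHH, HBCM]. Write $Q=\nabla u$. The **median set** is $\partial u(0)$.

Suppose that $\rho$ and $1/\rho$ are locally bounded on $\mathbb R^n$. Figalli [F2] proved that $Q$ is a homeomorphism from $B_1\setminus\{0\}$ onto $\mathbb R^n\setminus\partial u(0)$, that the median set has measure zero, and that it is a point when $n=2$. Convex supports were treated in [BGH]. These works leave open whether the median is unique when $n\geq3$.

**Theorem 1.3.** *Let $\rho$ and $1/\rho$ be locally bounded on $\mathbb R^n$. Then the median set is a single point $y_0$, and $Q:B_1\to\mathbb R^n$ is a homeomorphism. If $\rho$ is Hölder continuous at $y_0$, then*
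$$Q(x)=y_0+\Big(\frac{|x|}{\omega_n\rho(y_0)}\Big)^{1/n}\Big(\frac{x}{|x|}+o(1)\Big)\qquad\text{as }x\to0.$$

Thus the innermost quantile regions are asymptotically Euclidean balls, however anisotropic the distribution may be.

For $\alpha>0$ the method controls solutions at infinity instead. This applies to translating solitons of the flow by the power $\mathcal K^\sigma$ of the Gauss curvature. Urbas [U] classified the complete translators for $\sigma>1/2$. Jian–Wang [JW] constructed infinitely many non-radial ones for $\sigma<1/2$. For surfaces and $\sigma<1/4$, Choi–Choi–Kim [CCK] proved, building on [DS], that the rescaled level sets converge to a shrinker, and they classified the translators. We prove the convergence theorem in every dimension.

**Theorem 1.4.** *Let $n\ge2$ and $0<\sigma<\frac1{n+2}$. Let $\Sigma\subset\mathbb R^{n+1}$ be the smooth boundary of a closed convex set, with outer normal $\nu$ and Gauss curvature $\mathcal K>0$, such that $\mathcal K^\sigma=-\nu\cdot e_{n+1}$. Set*
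$$\beta=\frac{1+(n-2)\sigma}{1-2\sigma}.$$
*Then $\Sigma$ is the graph of a function $v$ defined on all of $\mathbb R^n$. As $R\to\infty$, the functions $R^{-\beta}v(Ry)$ converge in $C^\infty_{\rm loc}(\mathbb R^n\setminus\{0\})$ to a positive $\beta$-homogeneous function $V$. The closed hypersurface $\{V=1\}\subset\mathbb R^n$ shrinks homothetically under the flow by the power $\sigma/(1-\sigma)$ of its Gauss curvature.*

We do not classify the translators with a given limit $V$, as [CCK] does for $n=2$. Nor do we treat the behavior of (MA) at the origin for $\alpha>0$.

Our strategy comes from the work of Collins–Firester–Tong [CFT] on optimal transport between convex domains. They show that sections are round unless the pair of tangent cones degenerates under $\mathrm{SL}(n)$ to a pair carrying a homogeneous solution. They exclude such limits by estimates for a Mahler type volume, or by obstructions coming from one-parameter groups. Here it is a density, rather than a cone, that degenerates. Proposition 3.2 is the corresponding volume estimate, and Lemma 4.1 contains the corresponding obstruction. A variant of their Mahler functional also serves as the energy in the proof that the limit $V$ is unique.

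The monotonicity formula is that of [CT]. We reprove it in a form that needs neither doubling nor regularity. The reflection in Lemma 4.1 is borrowed from the study of entropy points in [GN, AGN]. The uniqueness argument follows the method of Simon [S], in a discrete form similar to [CM].

### 1.1. Outline

Section 2 fixes notation and proves the monotonicity formula. Section 3 proves the volume estimate for degenerating sections. Section 4 treats homogeneous solutions and blow-ups. Theorems 1.2 and 1.3 are proved in Section 5, and Theorem 1.4 in Section 6.

## 2. Preliminaries

### 2.1. Notation

- We put
$$m=1+\frac\alpha n,\qquad \gamma=1+m,\qquad \kappa=\frac{nm}{\gamma},\qquad d\mu=|x|^\alpha dx.$$
The radial solution of (MA) has degree $\gamma$, and its Legendre transform has degree $\gamma/m$.
- We write $a\approx b$ if $a/b$ lies between two positive constants independent of the scale.
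- The function $u:\mathbb R^n\to[0,\infty]$ is lower semicontinuous, convex and finite near $0$, with $u(0)=0$. Its Legendre transform $v=u^*$ satisfies $v\ge0=v(0)$.
- The **sections** are $S_s=\{u\le s\}$ and $T_s=\{v\le s\}$. The set $T_s$ is compact, and $T_{Cs}\subset CT_s$ for $C\ge1$.
- We put $\psi=x\cdot\nabla u$ and $\psi^*=y\cdot\nabla v$, with the value $+\infty$ outside the domains of $u$ and $v$. These functions are non-decreasing along rays. We set $D_s=\{\psi\le s\}$ and $D_s^*=\{\psi^*\le s\}$.
- We denote by $b_1\le\dots\le b_n$ the semi-axes of the John ellipsoid of $T_s$, so that $|T_s|\approx b_1\cdots b_n$.

Convexity gives $u(x)\le\psi(x)\le u(2x)$, and likewise for $v$. Hence, up to null sets,
$$\tfrac12S_s\subset D_s\subset S_s,\qquad \tfrac12T_s\subset D_s^*\subset T_s. \tag{2.1}$$

We use two results from the literature.

**Theorem A** (Caffarelli [C1, C2]; see also [F1]). *Suppose $0<\lambda\le\det D^2u\le\Lambda$ in an open set. Then the set where $u$ agrees with a supporting affine function is a point, or has no extreme point in that open set. Strictly convex solutions with smooth positive density are smooth, with interior estimates depending on the modulus of convexity.*

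**Theorem B** (Andrews [A] for $n=2$; Brendle–Choi–Daskalopoulos [BCD]). *Let a smooth closed convex hypersurface in $\mathbb R^n$ have Gauss curvature $\mathcal K>0$ and support function $h$. If $\mathcal K^q=ch$ with $q>\frac1{n+1}$, then it is a sphere centered at the origin.*

### 2.2. Transport pairs

**Definition 2.1.** Let $F$ be locally integrable and positive a.e. We call $(u,v)$ a **transport pair** with density $F$ below height $s_0\in(0,\infty]$ if, for each $s<s_0$, the map $\nabla u$ pushes $F\,dx$ on $D_s$ forward to Lebesgue measure on $D_s^*$.

If $\det D^2u=F$ in the Alexandrov sense on an open set $\Omega$, then $\nabla u$ and $\nabla v$ are a.e. inverse to each other. They exchange $F\,dx$ on $\Omega$ with Lebesgue measure on $\partial u(\Omega)$, and $\psi^*\circ\nabla u=\psi$. This gives three kinds of transport pairs.

(a) Let $u$ be as in Theorem 1.2, normalized by an affine function so that $u\ge0=u(0)$. Redefine it to be $+\infty$ outside a small closed ball $\overline B$. Strict convexity at $0$ says that $\partial v=\{0\}$ on $\{v=0\}=\partial u(0)$. For small $s$ we therefore have $S_s\subset B$ and $T_s\subset\partial u(B)$. So $(u,v)$ is a transport pair below some height.

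(b) An Alexandrov solution on all of $\mathbb R^n$ gives a transport pair with $s_0=\infty$.

(c) The same holds if $\nabla u$ is a diffeomorphism, with Jacobian $F$, between the interiors of the domains of $u$ and $v$.

### 2.3. Monotonicity

Fix a smooth function $\eta$ with $\eta=1$ on $[0,\frac12]$, $\eta'<0$ on $(\frac12,1)$ and $\eta=0$ on $[1,\infty]$. For a transport pair and $s<s_0$, define
$$N(s)=\int\eta(\psi/s)F\,dx=\int\eta(\psi^*/s)\,dy,\qquad \Theta(s)=s^{-\kappa}N(s).$$
By (2.1),
$$4^{-n}|T_s|\le N(s)\le|T_s|. \tag{2.2}$$
By Alexandrov's theorem, for a.e. $x\in D_s$ the function $u$ is twice differentiable at $x$ and $v$ is twice differentiable at $\nabla u(x)$. The two Hessians are then inverse to each other. We put
$$A=D^2u(x)[x,x],\qquad \zeta_s=-s^{-1}\eta'(\psi/s)\ge0,$$
$$E(s)=\int\zeta_s(\psi+A)F\,dx-(n+\alpha)N(s).$$

**Proposition 2.2.** *For a transport pair, $s<s_0$ and any $b>-n$,*
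$$\int\zeta_s(\psi+A)|x|^b\,dx\le(n+b)\int\eta(\psi/s)|x|^b\,dx, \tag{2.3}$$
$$\gamma^2s^{\kappa+1}\Theta'(s)\le E(s)-\int\zeta_s\frac{(A-m\psi)^2}{A}F\,dx. \tag{2.4}$$
*If $u$ solves (MA) on $\mathbb R^n$ and $\Theta$ is constant, then $u$ is $\gamma$-homogeneous.*

*Proof.* On almost every ray, $\phi(r)=\eta(\psi(r\theta)/s)$ is non-increasing and satisfies $-r\phi'=\zeta_s(\psi+A)$ a.e. Therefore
$$\int_0^\infty(-\phi')r^{n+b}\,dr\le(n+b)\int_0^\infty\phi\, r^{n+b-1}\,dr.$$
When the right side is finite, equality forces $\phi$ to be absolutely continuous. Integrating in $\theta$ gives (2.3).

Apply the same argument to $v$ with $b=0$, and change variables. This gives
$$\int\zeta_s(\psi+B)F\,dx\le nN(s),\qquad B=(D^2u)^{-1}[\nabla u,\nabla u].$$
Multiply by $m^2$, add the definition of $E$, and use $n+\alpha=nm$. We obtain
$$\int\zeta_s\big(\gamma^2\psi+A+m^2B-2m\psi\big)F\,dx\le nm\gamma N+E.$$
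By Cauchy–Schwarz, $B\ge\psi^2/A$, so $A+m^2B-2m\psi\ge(A-m\psi)^2/A$. Since $sN'=\int\zeta_s\psi F\,dx$ and $nm\gamma=\kappa\gamma^2$, this is (2.4).

If $F=|x|^\alpha$, then $E\le0$ by (2.3). If moreover $\Theta$ is constant, then $E=0$ for every $s$, and $A=m\psi$ a.e. on $\{\psi>0\}$. Use the equality case above for all rational $s$. On almost every ray, $\psi$ is then continuous, is locally absolutely continuous where it is positive, and satisfies $r\psi'=\gamma\psi$ there. So $\psi=c(\theta)r^\gamma$ on almost every ray, and $u$ is homogeneous. ∎

## 3. Degenerations and the Mahler volume

We now show that eccentricity of $T_s$ has a definite effect on $\Theta(s)$. Choose orthonormal coordinates along the axes of the John ellipsoid of $T_s$, and let
$$\mathcal B(t)=\{x:|x_i|\le ts/b_i\text{ for all }i\}.$$
This box plays the role of the polar body of $T_s$. The Mahler type product $|T_s|\,|\mathcal B(1)|$ is comparable to $s^n$, whatever the shape of $T_s$.

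**Lemma 3.1.** *For a transport pair and $s<s_0$, there are constants $c,C$ depending only on $n$ such that*
$$\int_{D_s}|x_i|F\,dx\le C\frac{s}{b_i}|T_s|,\qquad \mathcal B(c)\subset\tfrac12S_s, \tag{3.1}$$
$$\int_{\mathcal B(c)}F\,dx\le|T_s|\le C\int_{\mathcal B(C)\cap D_s}F\,dx. \tag{3.2}$$

*Proof.* On a line parallel to $e_i$, the total variation of $v$ inside $T_s$ is at most $2s$. The projection of $T_s$ along $e_i$ has measure at most $C|T_s|/b_i$. Hence $\int_{T_s}|\partial_iv|\,dy\le Cs|T_s|/b_i$, which gives the first claim.

Since $0\in T_s$, we have $|y_i|\le2nb_i$ on $T_s$. So if $c$ is small and $x\in\mathcal B(2c)$, then $x\cdot y\le s$ for all $y\in T_s$. If $s<v(y)<\infty$, then $sy/v(y)\in T_s$, and so $x\cdot y\le v(y)$. Thus $u(x)\le s$, which is the second claim.

The left inequality in (3.2) now follows from (2.1). For the right one, (2.1) gives $\int_{D_s}F\ge2^{-n}|T_s|$. By (3.1) and Markov's inequality, at least half of this mass lies in $\mathcal B(C)$. ∎

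**Proposition 3.2.** *There is $\tau=\tau(n,\alpha)>0$ with the following properties.*

*(i) If $\alpha<0$ and $F\le\Lambda|x|^\alpha$, then $\Theta(s)\le C(b_1/b_n)^\tau$.*

*(ii) If $\alpha>0$ and $F\ge\lambda|x|^\alpha$, then $\Theta(s)\ge c\,(b_n/b_1)^\tau$.*

*Proof.* Let $r_i=s/b_i$. Then $r_1\ge\dots\ge r_n$ and $\prod r_i\approx s^n/|T_s|$.

(i) Take $\theta_1=|\alpha|/n+\epsilon$ and $\theta_n=|\alpha|/n-\epsilon$, and let $\theta_i=|\alpha|/n$ otherwise. Choose $\epsilon>0$ so small that every $\theta_i$ lies in $(0,1)$. Since $\sum\theta_i=|\alpha|$, we have $|x|^\alpha\le\prod|x_i|^{-\theta_i}$. By (3.2),
$$|T_s|\le C\prod r_i^{1-\theta_i}\le C\Big(\frac{s^n}{|T_s|}\Big)^m\Big(\frac{b_1}{b_n}\Big)^\epsilon.$$
Thus $|T_s|^\gamma\le Cs^{nm}(b_1/b_n)^\epsilon$, and (2.2) finishes the proof.

(ii) We use $F\ge\lambda|x_1|^\alpha$ and $r_1^n\ge(r_1/r_n)\prod r_i$. By (3.2),
$$|T_s|\ge c\,r_1^\alpha\prod r_i\ge c\Big(\frac{s^n}{|T_s|}\Big)^m\Big(\frac{b_n}{b_1}\Big)^{\alpha/n},$$
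and we conclude in the same way. ∎

For $F=|x|^\alpha$, the function $\Theta$ is non-increasing by Proposition 2.2. It is therefore bounded below as $s\to0$ and bounded above as $s\to\infty$. So Proposition 3.2 rules out degeneration of $T_s$ at the origin when $\alpha<0$, and at infinity when $\alpha>0$.

## 4. Homogeneous solutions

The volume estimate controls the shape of $T_s$, but not the position of the origin inside it. A limit could therefore vanish along a ray. The next lemma excludes this, using translations in the $y$ variable.

**Lemma 4.1.** *Let $U\ge0$ be a convex $\gamma$-homogeneous solution of (MA) on $\mathbb R^n$. Away from the origin, $U$ is positive and smooth, with $D^2U>0$. The function $h=(\gamma U)^{1/\gamma}$ is the support function of a smooth convex body with Gauss curvature*
$$\mathcal K=m\,h^{n+1+\alpha}. \tag{4.1}$$
*The sections of $V=U^*$ are dilates of this body. If $\alpha<0$, then $U=\gamma^{-1}m^{-1/n}|x|^\gamma$.*

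*Proof.* We have $V\ge c|y|^{\gamma/m}$, and $V(\nabla U)=mU$ by Euler's identity. Let $Z=\{U=0\}$, a closed convex cone. The closure of the domain of $V$ is $\{y:y\cdot z\le0\text{ for all }z\in Z\}$. This domain has interior, so $Z$ contains no line.

Suppose $Z\ne\{0\}$. Take $y_0$ in the interior of the domain of $V$, and let $e$ be the point of $Z$ nearest to $-y_0$. Then
$$e\cdot z\ge-y_0\cdot z>0\qquad\text{for all }z\in Z\setminus\{0\}.$$
So $e\neq0$, and $-e$ lies in the interior of the domain of $V$. Each line $t\mapsto y+te$ meets this interior in a half-line $\{t<t_0\}$, and $V\to\infty$ as $t\to-\infty$. Integrating $\partial_eV\exp(-V)$ along these lines, and changing variables, gives
$$\int(x\cdot e)\exp(-mU)\,d\mu=\int\partial_eV\exp(-V)\,dy\le0.$$
The integrals converge absolutely, since $\exp(-V)$ is unimodal on each line and decays rapidly.

On the other hand, $U$ is non-increasing in the direction $e$, because it is convex and vanishes on $\mathbb R_+e$. Let $\bar x$ be the reflection of $x$ in $e^\perp$. Then $U(x)\le U(\bar x)$ whenever $x\cdot e>0$, with strict inequality at $x=e$. Since $\mu$ is invariant under the reflection, the first integral is positive. This contradiction shows that $Z=\{0\}$.

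Now $U$ grows superlinearly, so its contact sets are compact. A contact set with more than one point would have an extreme point other than $0$, contradicting Theorem A. So $U$ is strictly convex, and hence smooth away from $0$.

The function $h$ is convex and $1$-homogeneous, and $D^2U=h^mD^2h+mh^{m-1}\nabla h\otimes\nabla h$. On the unit sphere this gives
$$1=\det D^2U=m\,h^{nm+1}\det(\nabla^2h+h\,\mathrm{Id}),$$
which is (4.1). The Legendre transform of $h^\gamma/\gamma$ is a multiple of a power of the gauge of the body, which gives the claim about $V$. If $\alpha<0$, Theorem B applies with $q=1/(n+1+\alpha)$, so $h$ is constant on the sphere. ∎

For $r>0$ put
$$u_r(x)=r^{-\gamma}u(rx),\qquad v_r(y)=u_r^*(y)=r^{-\gamma}v(r^my),\qquad F_r(x)=r^{-\alpha}F(rx).$$
The pair $(u_r,v_r)$ has density $F_r$, and its monotone quantity is $s\mapsto\Theta(r^\gamma s)$.

**Proposition 4.2.** *Consider either a pair of type (a) with $r,s\to0$, or a pair of type (c) with $r,s\to\infty$. Suppose that*
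$$\Theta(s)\to\Theta_*\in(0,\infty),\qquad b_n\le Cs^{m/\gamma},\qquad F_r\to|x|^\alpha\ \text{ in }L^1_{\rm loc}.$$
*Then every sequence of rescalings $u_r$ has a subsequence converging locally uniformly on $\mathbb R^n$ to a $\gamma$-homogeneous solution $U\ge0$ of (MA), and $\Theta_U\equiv\Theta_*$.*

*Proof.* By (3.1), $S_s$ contains the ball of radius $cs^{1/\gamma}$ about $0$. Hence the $u_r$ are eventually finite and bounded on each ball, and a subsequence converges to some $U\ge0=U(0)$. By weak continuity of the Monge–Ampère measure, $U$ solves (MA).

The Legendre transform is continuous under epi-convergence [RW, Theorems 7.17 and 11.34]. So $v_r\to V=U^*$ locally uniformly in the interior of the domain of $V$, and the gradients converge a.e. there. Also, $v_r\to\infty$ outside the closure of that domain. For fixed $s$, the sets $\{v_r\le s\}$ are uniformly bounded. Dominated convergence in the $y$ variable now gives
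$$\Theta_U(s)=\lim\Theta(r^\gamma s)=\Theta_*\qquad\text{for every }s>0.$$
By Proposition 2.2, $U$ is homogeneous. ∎

## 5. Singular densities

Throughout this section $-n<\alpha<0$ and $F=f|x|^\alpha$, and $(u,v)$ is a pair of type (a).

### 5.1. Differentiability

The idea is that the sections of $u$ cut off by different supporting planes at $0$ all have comparable mass, because they all correspond to the same section of $v$.

*Proof of Theorem 1.2(i).* Let $K=\partial u(0)$, and suppose that $K$ is not a point. Normalize $u$ so that $0$ lies in the relative interior of $K$. Let $h_K$ be the support function of $K$, and let $\pi$ be the orthogonal projection onto its span. Then $u\ge h_K\ge c|\pi x|$. As $s\to0$, the sets $T_s$ decrease to $K$, and $u(sx)/s\to h_K(x)$ locally uniformly.

For $p\in K$, put $u^p=u-p\cdot x$ and $S^p_s=\{u^p\le s\}$. The Legendre transform of $u^p$ has sections $T_s-p$. By (2.1) and the homogeneity of $\mu$, for small $s$,
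$$\mu(S^p_s)\approx|T_s|. \tag{5.1}$$
We distinguish two cases.

*Case 1: $|T_s|\le C_0s^{n+\alpha}$ along a sequence $s\to0$.* Since $u$ is Lipschitz near $0$, we have $B_{cs}\subset D_s$, so $\nabla u$ maps $B_{cs}$ into $T_s$. For a.e. $x\in B_c$, the gradients $\nabla u(sx)$ converge along the sequence to $\nabla h_K(x)$, which lies in the relative boundary of $K$.

Fix $\epsilon\in(0,1)$. The compact sets $(1-\epsilon)T_s$ decrease to $(1-\epsilon)K$, which misses that relative boundary. So $\nabla u(sx)\notin(1-\epsilon)T_s$ eventually. By Fatou's lemma,
$$\lambda\mu(B_c)\le\liminf s^{-n-\alpha}\,|T_s\setminus(1-\epsilon)T_s|\le n\epsilon C_0.$$
This is false for small $\epsilon$.

*Case 2: $s^{-n-\alpha}|T_s|\to\infty$ as $s\to0$.* Choose a unit vector $e$ in the span of $K$, and $p\in K$ with $p\cdot e=h_K(e)$. Then $u^p(te)=o(t)$ as $t\downarrow0$. There is $C_1\ge1$ such that $|x\cdot e|\le C_1s$ and $|p\cdot x|\le C_1s$ on $S_s$.

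Fix an integer $M$, and let $G=\frac12S_s\setminus B_{2MC_1s}$. By (5.1) and the hypothesis of this case, $\mu(G)\ge c|T_s|$ for small $s$, with $c$ independent of $M$. Consider the translates
$$G+te,\qquad t=2iC_1s,\quad 0\le i<M.$$
They are pairwise disjoint. Each has measure at least $2^\alpha\mu(G)$, because $|x+te|\le2|x|$ for $x\in G$. By convexity, for $x\in G$ and small $s$,
$$u^p(x+te)\le\tfrac12u^p(2x)+\tfrac12u^p(2te)\le C_1s+o(s)\le2C_1s.$$
So all the translates lie in $S^p_{2C_1s}$. By (5.1),
$$2^\alpha cM|T_s|\le\mu(S^p_{2C_1s})\le C|T_{2C_1s}|\le C(2C_1)^n|T_s|.$$
This is false for large $M$. ∎

### 5.2. Radial behavior

*Proof of Theorem 1.2(ii).* We may assume $f_0=1$ and $\nabla u(0)=0$. By part (i) and strict convexity, both $S_s$ and $T_s$ shrink to $\{0\}$ as $s\to0$.

On $D_s$ we have $|\nabla u|\le Cb_n$, and therefore
$$|F-|x|^\alpha|\le Cb_n^\delta|x|^\alpha+C|x|^{\alpha+\delta}.$$
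Applying (2.3) with $b=\alpha$ and $b=\alpha+\delta$, and using $f\geq\lambda$, gives
$$E(s)\le Cb_n^\delta N(s)+C\int_{D_s}|x|^\delta F\,dx.$$
We bound the last integral in two ways: by the diameter of $S_s$, and by (3.1) with Hölder's inequality. Then (2.4) yields
$$\frac{d\log\Theta}{d\log s}\le Cb_n^\delta+C\min\Big\{\operatorname{diam}S_s,\ \frac{s}{b_1}\Big\}^\delta. \tag{5.2}$$

The right side of (5.2) tends to zero, so $\Theta(s)\ge c_\epsilon s^\epsilon$ for every $\epsilon>0$. Combine this with Proposition 3.2(i) and $\prod b_i\approx s^\kappa\Theta(s)$. We find $b_i=s^{m/\gamma+o(1)}$ for each $i$. Since $0<m/\gamma<1$, the right side of (5.2) is in fact $O(s^{\delta'})$ for some $\delta'>0$.

Hence $\log\Theta(s)-Cs^{\delta'}$ is non-increasing in $s$. It is bounded above by Proposition 3.2(i), so $\Theta$ has a finite positive limit as $s\to0$. Applying Proposition 3.2(i) once more gives $b_n\approx b_1\approx s^{m/\gamma}$.

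By Proposition 4.2 and Lemma 4.1, $u_r\to\gamma^{-1}m^{-1/n}|x|^\gamma$ locally uniformly as $r\to0$. The limit is $C^1$, so the subgradients converge uniformly on the unit sphere. This is the stated expansion. ∎

*Proof of Theorem 1.3.* The target density is positive on all of $\mathbb R^n$. So the potential $u$ is an Alexandrov solution of
$$\det D^2u=\frac{|x|^{1-n}}{n\omega_n\,\rho(\nabla u)}\quad\text{in }B_1;$$
see [F2]. Since $\nabla u$ is bounded near $0$, the factor $f=1/(n\omega_n\rho(\nabla u))$ lies between two positive constants there. By Figalli's theorem, $Q$ is injective on $B_1\setminus\{0\}$. So $u$ is not affine on any segment, and in particular it is strictly convex at the origin.

Theorem 1.2(i) shows that $\partial u(0)=\{y_0\}$. Then $Q:B_1\to\mathbb R^n$ is a continuous bijection, and it is a homeomorphism by invariance of domain. If $\rho$ is Hölder continuous at $y_0$, then Theorem 1.2(ii) applies with $f_0=1/(n\omega_n\rho(y_0))$ and gives the expansion. ∎

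## 6. Translators

We now prove Theorem 1.4. We first obtain the growth rate and subsequential convergence, and then show that the limit is unique.

### 6.1. Blow-downs

Put $\alpha=\frac1\sigma-(n+2)>0$, so that $\beta=\gamma/m$. Every outer normal of $\Sigma$ points strictly downward. So $\Sigma$ is the graph of a smooth function $v$ on an open convex set, with $v\to\infty$ at its boundary and
$$\det D^2v=(1+|\nabla v|^2)^{-\alpha/2}.$$
By [R, Theorem 26.5], $\nabla v$ is a diffeomorphism onto the interior of the domain of $u=v^*$.

Move a point of the domain of $v$ to the origin, and subtract the tangent affine function there, with slope $x_0$. This does not affect the conclusions of the theorem, because $\beta>1$. We obtain a pair of type (c) with density
$$F=(1+|x+x_0|^2)^{\alpha/2}\approx(1+|x|)^\alpha.$$
With $\delta=\min\{1,\alpha\}$, we have $|F-|x|^\alpha|\le C(1+|x|^{\alpha-\delta})$.

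By Proposition 3.2(ii), $N(s)\ge cs^\kappa$. By (2.3) with $b=\alpha,\ \alpha-\delta,\ 0$, we have for every $R\ge1$
$$E(s)\le C\int_{D_s}(1+|x|)^{\alpha-\delta}dx\le CR^{n+\alpha}+CR^{-\delta}N(s).$$
Choosing $R^{n+\alpha+\delta}=N(s)$ gives, for large $s$ and some $\delta'>0$,
$$E(s)\le Cs^{-\delta'}N(s). \tag{6.1}$$
By (2.4), $\log\Theta(s)+Cs^{-\delta'}$ is non-increasing for large $s$. It is bounded below, so $\Theta(s)\to\Theta_*\in(0,\infty)$. Proposition 3.2(ii) then gives $b_n\approx b_1\approx s^{m/\gamma}$.

Proposition 4.2 and Lemma 4.1 now apply. The function $u$ is finite on $\mathbb R^n$, and every subsequential limit of $u_r$ is a positive homogeneous solution of (MA). It follows that $u\approx|x|^\gamma$ for large $|x|$. Hence $v$ is finite on $\mathbb R^n$, with $v\approx|y|^\beta$ for large $|y|$.

By Theorem A, the subsequential convergence of $u_r$ holds in $C^\infty_{\rm loc}(\mathbb R^n\setminus\{0\})$. The same is then true of $v_r$. Since $n+1+\alpha=(1-\sigma)/\sigma$, equation (4.1) says that the level sets of each limit $V$ are shrinkers for the power $\sigma/(1-\sigma)$. It remains to prove that there is only one limit.

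### 6.2. Uniqueness of the limit

Write $u(e^t\theta)=e^{\gamma t}w(t,\theta)$, and use dots for derivatives in $t$. Let $\mathcal L$ be the set of limits of $w(t,\cdot)$ as $t\to\infty$. It is compact in $C^\infty(S^{n-1})$, and $\dot w\to0$ smoothly. It suffices to prove that
$$\int^\infty\|\dot w\|_{L^2(S^{n-1})}\,dt<\infty. \tag{6.2}$$

Fix $\epsilon_0>0$ with $2\epsilon_0\le\min\{\delta,\gamma\delta'\}$. Fix $L_0$ so large that the annulus $\mathcal A=\{e^{-L_0}\le|x|\le e^{L_0}\}$ contains $\{\frac14\le\gamma U\le2\}$ for every limit $U$. For an integer $L\geq L_0+2$ and large integers $j$, put
$$d_j^2=\int_j^{j+1}\|\dot w\|_{L^2}^2\,dt+e^{-2\epsilon_0j},\qquad \bar d_j=\sum_{|i-j|\le L}d_i.$$

**Step 1: elliptic estimates.** Let $r=e^j$, and put
$$z=x\cdot\nabla u_r-\gamma u_r=|x|^\gamma\,\dot w(j+\log|x|,\cdot).$$
Differentiating the equation gives
$$(u_r)^{ik}z_{ik}=x\cdot\nabla\log F_r-\alpha.$$
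On a fixed neighborhood of $\mathcal A$, this equation is uniformly elliptic with uniformly smooth coefficients, and its right side is $O(1/r)$ in every $C^k$ norm. Let $\bar u=|x|^\gamma w(j,\cdot)$, which is convex for large $j$. Interior estimates give
$$\|z\|_{C^3(\mathcal A)}+\|u_r-\bar u\|_{C^3(\mathcal A)}\le C\bar d_j. \tag{6.3}$$

**Step 2: the dissipation.** For large $|x|=e^t$, we have $A\approx\psi\approx|x|^\gamma$ and $A-m\psi=e^{\gamma t}(\ddot w+\gamma\dot w)$. Where $\psi\ge e^{\gamma j}$,
$$\int_{e^{\gamma j}}^\infty s^{-\kappa-1}\zeta_s\,ds=c\,\psi^{-\kappa-1}.$$
Integrate (2.4) from $e^{\gamma j}$ to $\infty$, and use (6.1) and $\gamma\kappa=n+\alpha$. We obtain
$$\int_{j+L_0}^\infty\|\ddot w+\gamma\dot w\|_{L^2}^2\,dt\le C|\Theta(e^{\gamma j})-\Theta_*|+Ce^{-2\epsilon_0j}.$$
Expanding the square, the left side is at least $\gamma^2\int_{j+L_0}^\infty\|\dot w\|_{L^2}^2\,dt-\gamma\|\dot w(j+L_0)\|_{L^2}^2$. By (6.3),
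$$R_j:=\sum_{i\ge j}d_i^2\le C|\Theta(e^{\gamma j})-\Theta_*|+C\bar d_j^{\,2}. \tag{6.4}$$

**Step 3: comparison with a Mahler functional.** For convex $\Phi$, define
$$\mathcal M(\Phi)=\frac1\gamma\int\eta(\gamma\Phi)\,d\mu+\frac m\gamma\int\eta\Big(\frac\gamma m\Phi^*\Big)dy.$$
With $\psi_r=x\cdot\nabla u_r$, we have
$$\gamma u_r=\psi_r-z,\qquad \frac\gamma m\,v_r(\nabla u_r)=\psi_r+\frac zm.$$
Write both integrals in $\mathcal M(u_r)$ against $F_r\,dx$, at a cost of $O(r^{-\delta})$, and expand $\eta$ about $\psi_r$. The three cutoffs agree outside $\mathcal A$, and the terms linear in $z$ cancel. Hence
$$\mathcal M(u_r)=\Theta(e^{\gamma j})+O(\bar d_j^{\,2}).$$

Since $\delta\Phi^*=-\xi\circ\nabla\Phi^*$ when $\delta\Phi=\xi$, the first variation of $\mathcal M$ is
$$\delta\mathcal M_\Phi[\xi]=\int\xi\Big[\eta'(\gamma\Phi)|x|^\alpha-\eta'\Big(\frac\gamma m(x\cdot\nabla\Phi-\Phi)\Big)\det D^2\Phi\Big]dx. \tag{6.5}$$
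For $\Phi$ on the segment from $u_r$ to $\bar u$, the bracket is supported in $\mathcal A$, and it is $O(\bar d_j)$ by (6.3). So is $\xi=\bar u-u_r$ on $\mathcal A$. Therefore
$$\mathcal M(\bar u)=\Theta(e^{\gamma j})+O(\bar d_j^{\,2}). \tag{6.6}$$

**Step 4: the Łojasiewicz–Simon inequality.** For $\phi$ near $\mathcal L$ in $C^{2,1/2}(S^{n-1})$, let
$$\mathcal P(\phi)=\det D^2(|x|^\gamma\phi)\big|_{S^{n-1}},\qquad \mathcal E(\phi)=\mathcal M(|x|^\gamma\phi).$$
Integrating in polar coordinates gives
$$\mathcal E(\phi)=c\int_{S^{n-1}}\phi^{-\kappa}\big(1+m\mathcal P(\phi)\big)\,d\theta,$$
so $\mathcal E$ is real analytic. By (6.5), its $L^2$-gradient is a positive multiple of $\phi^{-\kappa-1}(\mathcal P(\phi)-1)$. This is an analytic map into $C^{1/2}(S^{n-1})$. It vanishes on $\mathcal L$, and there its derivative is a second order elliptic operator, hence Fredholm of index zero.

The Łojasiewicz–Simon inequality [S], in the Banach space form of [FM], applies to exactly this situation. It says that each $\phi_0\in\mathcal L$ has a neighborhood on which
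$$|\mathcal E(\phi)-\mathcal E(\phi_0)|\le C\|\mathcal P(\phi)-1\|_{C^{1/2}}^{1+\epsilon}$$
for some $\epsilon\in(0,1)$. By compactness, one choice of $C$ and $\epsilon$ works near all of $\mathcal L$. By Proposition 4.2, $\mathcal E=\Theta_*$ on $\mathcal L$.

By (6.3) and the equation for $u_r$, we have $\|\mathcal P(w(j,\cdot))-1\|_{C^{1/2}}\le C\bar d_j$. Combining this with (6.4) and (6.6) gives
$$R_j\le C\bar d_j^{\,1+\epsilon}\le C(R_{j-L}-R_{j+L+1})^{(1+\epsilon)/2}.$$

**Step 5: summation.** Fix a large $j_0$. Put $a_k=R_{j_0+k(2L+1)}$ and $q=\frac{1-\epsilon}{1+\epsilon}\in(0,1)$. The last inequality gives
$$a_{k+1}^{1+q}\le C(a_k-a_{k+1}).$$
This implies $a_{k+1}^{-q}-a_k^{-q}\ge c>0$. Indeed, if $a_{k+1}\ge a_k/2$ this follows from the mean value theorem, and otherwise it follows from $a_k\le a_0$.

Hence $R_j\le Cj^{-1/q}$, where $1/q>1$. By Cauchy–Schwarz on dyadic blocks,
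$$\sum_jd_j\le C\sum_l2^{l/2}R_{2^l}^{1/2}<\infty.$$
This proves (6.2). So $\mathcal L$ is a single point, and the proof of Theorem 1.4 is complete. ∎

## References

[A] B. Andrews, *Classification of limiting shapes for isotropic curve flows*, J. Amer. Math. Soc. 16 (2003).

[AGN] B. Andrews, P. Guan, L. Ni, *Flow by powers of the Gauss curvature*, Adv. Math. 299 (2016).

[BCD] S. Brendle, K. Choi, P. Daskalopoulos, *Asymptotic behavior of flows by powers of the Gaussian curvature*, Acta Math. 219 (2017).

[BGH] E. del Barrio, A. González-Sanz, M. Hallin, *A note on the regularity of optimal-transport-based center-outward distribution and quantile functions*, J. Multivariate Anal. 180 (2020).

[C1] L. Caffarelli, *A localization property of viscosity solutions to the Monge–Ampère equation and their strict convexity*, Ann. of Math. 131 (1990).

[C2] L. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. 131 (1990).

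[CCK] B. Choi, K. Choi, S. Kim, *Translating surfaces under flows by sub-affine-critical powers of Gauss curvature*, arXiv:2104.13186.

[CFT] T. C. Collins, B. Firester, F. Tong, *Optimal regularity of optimal transport and degenerations of convex cones*, arXiv:2609.37847.

[CGHH] V. Chernozhukov, A. Galichon, M. Hallin, M. Henry, *Monge–Kantorovich depth, quantiles, ranks and signs*, Ann. Statist. 45 (2017).

[CM] T. H. Colding, W. P. Minicozzi II, *On uniqueness of tangent cones for Einstein manifolds*, Invent. Math. 196 (2014).

[CT] T. C. Collins, F. Tong, *Boundary regularity of optimal transport maps on convex domains*, arXiv:2507.05395.

[DS] P. Daskalopoulos, O. Savin, *On Monge–Ampère equations with homogeneous right-hand sides*, Comm. Pure Appl. Math. 62 (2009).

[F1] A. Figalli, *The Monge–Ampère Equation and Its Applications*, European Mathematical Society, 2017.

[F2] A. Figalli, *On the continuity of center-outward distribution and quantile functions*, Nonlinear Anal. 177 (2018).

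[FM] P. Feehan, M. Maridakis, *Łojasiewicz–Simon gradient inequalities for analytic and Morse–Bott functions on Banach spaces*, J. Reine Angew. Math. 765 (2020).

[GN] P. Guan, L. Ni, *Entropy and a convergence theorem for Gauss curvature flow in high dimension*, J. Eur. Math. Soc. 19 (2017).

[HBCM] M. Hallin, E. del Barrio, J. Cuesta-Albertos, C. Matrán, *Distribution and quantile functions, ranks and signs in dimension $d$: a measure transportation approach*, Ann. Statist. 49 (2021).

[JW] H. Jian, X.-J. Wang, *Existence of entire solutions to the Monge–Ampère equation*, Amer. J. Math. 136 (2014).

[R] R. T. Rockafellar, *Convex Analysis*, Princeton University Press, 1970.

[RW] R. T. Rockafellar, R. J-B Wets, *Variational Analysis*, Springer, 1998.

[S] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

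[U] J. Urbas, *Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers*, Math. Ann. 311 (1998).
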